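\documentclass[10pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mf}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\gBall}{\mathcal{B}}
\newcommand{\GK}{\mathrm{K}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\dz}{\mathrm{d}z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{vol}
\DeclareMathOperator{\arsinh}{arsinh}

\title{\sc ricci flow geometrises every surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Every Riemannian surface has a unique instantaneously complete Ricci flow. After rescaling, this flow is known to converge to a metric of constant curvature if the surface is closed or conformally hyperbolic. In this paper we prove that it always does so. Nothing is assumed about the curvature, completeness or asymptotics of the initial metric, and neither subsequences nor diffeomorphisms are needed. The main tool is a version of Koebe's distortion theorem for complete Ricci flows: once a conformal disc has been flowed for longer than its initial area divided by $4\pi$, all derivatives of the logarithm of the conformal factor obey universal interior bounds.

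We also determine exactly which metrics on the plane flow to Hamilton's cigar with its tip at a given point: they are those for which the area of $\{|z|<r\}$ is a slowly varying function of $r$. In particular, a complete flow on a noncompact surface that cannot be continued beyond a finite time $T$ always forms a cigar. Its curvature blows up at every point at least as fast as $T(T-t)^{-2}$, and this rate is sharp, including the constant.
\end{abstract}

\section{Introduction}

By the work of Hamilton \cite{Ham88} and Chow \cite{Cho91}, the Ricci flow $\partial_t g=-2\GK_g\,g$ takes any metric on a closed surface, up to scaling, to a conformal metric of constant curvature. On a noncompact surface the classical flow of Shi \cite{Shi89} cannot be expected to do the same. It needs a complete initial metric of bounded curvature, and Giesen and Topping \cite{GT13} showed that even then it may be stopped prematurely by a burst of unbounded curvature. The following flow has neither defect. Throughout, surfaces are connected and have no boundary.

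\begin{thm}[Giesen--Topping \cite{GT11}, Topping \cite{Top15}]
\label{thm:existence}
Let $(\Mf,g_0)$ be any smooth Riemannian surface. Set $T=\frac{\Vol_{g_0}\Mf}{4\pi\chi(\Mf)}\in(0,\infty]$ if it is conformal to $\mathbb S^2$, $\mathbb RP^2$ or $\C$, and $T=\infty$ otherwise. There is a smooth Ricci flow $(g(t))_{t\in[0,T)}$ with $g(0)=g_0$ that is complete for every $t>0$, and every other such flow is a restriction of it. It is maximally stretched: a conformal Ricci flow on $\Mf$ that starts below $g_0$ stays below $g(t)$. If $T<\infty$, then $\Vol_{g(t)}\Mf=4\pi\chi(\Mf)(T-t)$.
\end{thm}

For arbitrary initial metrics, its behaviour as $t\nearrow T$ is known in two situations.

\begin{thm}[\cite{Ham88,Cho91} and {\cite[Theorem 1.3]{GT11}}]
\label{thm:known}
If $\Mf$ is closed, then $g(t)/\Vol_{g(t)}\Mf$ converges smoothly to a metric of constant curvature. If $g_0$ is conformal to a complete hyperbolic metric $H$, then $g(t)/2t$ converges smoothly locally to $H$.
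\end{thm}

The introduction of \cite{GT13} asks how far geometrisation extends to noncompact surfaces. What Theorem \ref{thm:known} leaves open is the parabolic case: the plane, the cylinder and the M\"obius band. Here there is no hyperbolic flow lying below $g(t)$ to serve as a barrier, there is no scaling factor that works for all initial metrics, and the flow may become extinct in finite time. The existing results restrict the initial metric. On the plane, Wu \cite{Wu93}, Isenberg and Javaheri \cite{IJ09} and Ma \cite{Ma11} obtained convergence along subsequences, modulo diffeomorphisms, for certain complete metrics of bounded curvature, for example those uniformly equivalent to $|\dz|^2$. See \cite{IMS11} for a survey. Our main theorem answers the question in full.

\begin{thm}
\label{thm:main}
Let $(\Mf,g_0)$ be any smooth Riemannian surface, and let $(g(t))_{t\in[0,T)}$ be its Ricci flow from Theorem \ref{thm:existence}. Pick $x\in\Mf$ and define $\lambda(t)>0$ by $g(t)|_x=\lambda(t)\,g_0|_x$. Then
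\[
\frac{1}{\lambda(t)}\,g(t)\longrightarrow g_\infty\qquad\text{smoothly locally on $\Mf$ as }t\nearrow T,
\]
where $g_\infty$ is a complete metric of constant curvature that is conformal to $g_0$.
\end{thm}

Like Theorem \ref{thm:existence}, this result makes use of the uniformisation theorem. Its content is that the flow always finds the uniformising metric.

In a conformal coordinate we write $g(t)=u(z,t)|\dz|^2$, and the Ricci flow becomes
\begin{equation}
\label{eq:flow}
\partial_t u=\Delta\log u=-2\GK u .
\end{equation}
The symbols $\nabla$ and $\Delta$ are Euclidean, $\Disc_r(a)=\{|z-a|<r\}$, and $\Disc_r=\Disc_r(0)$. On the plane, Theorem \ref{thm:main} says that $u(z,t)/u(0,t)\to1$. This rests on a local estimate that holds on every noncompact surface.

\begin{thm}
\label{thm:distortion}
Let $(g(t))_{t\in[0,T)}$ be a smooth Ricci flow on a noncompact surface, complete for $t>0$. Suppose that a conformal coordinate $z$ identifies some open subset with $\Disc_R$. If $\delta>0$ and
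\[
(1+\delta)\,\frac{\Vol_{g(0)}\Disc_R}{4\pi}\le t<T,
\]
then for every $k\ge1$
\[
\bigl|\nabla^k\log u(\cdot,t)\bigr|\le\frac{C(k,\delta)}{R^k}\qquad\text{on }\Disc_{R/4}.
\]
\end{thm}

For the static Euclidean plane we have $u=|f'|^2$ with $f$ univalent, and this is Koebe's distortion theorem. Topping and Yin \cite{TY17} proved an upper bound for $u$ after the same waiting time, which we will use. No lower bound for $u$ is available, so \eqref{eq:flow} can be arbitrarily singular. The local Harnack inequality of DiBenedetto, Gianazza and Liao \cite{DGL12} deals with this by letting its constants depend on an integral norm of $\log u$. Some such dependence is unavoidable without completeness, as the static solutions $\eps\,\ee^{N\operatorname{Re}z}$ show.

Theorem \ref{thm:main} describes the flow on fixed compact sets. On the plane one can also follow the curvature out to larger conformal scales, and there one may find Hamilton's cigar
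\begin{equation}
\label{eq:cigar}
u(z,t)=\frac{a}{b\,\ee^{4t/a}+|z|^2},\qquad a,b>0 .
\end{equation}
Wu \cite{Wu93} and Hsu \cite{Hsu01} proved that this happens for certain initial metrics with a cylindrical end. Our next theorem gives a necessary and sufficient condition.

\begin{thm}
\label{thm:cigar}
Let $g_0$ be any smooth conformal metric on $\C$, let $u|\dz|^2$ be its Ricci flow from Theorem \ref{thm:existence}, and set $A(r)=\Vol_{g_0}\Disc_r$. The following are equivalent.
\begin{enumerate}
\item[(i)] $A(2r)/A(r)\to1$ as $r\to\infty$.
\item[(ii)] There are radii $\rho(t)>0$ such that
\[
\frac{u(\rho(t)z,t)}{u(0,t)}\longrightarrow\frac1{1+|z|^2}\qquad\text{smoothly locally on $\C$ as }t\nearrow T .
\]
\end{enumerate}
In this case, as $t\nearrow T$,
\begin{equation}
\label{eq:rho}
\rho(t)\to\infty,\qquad A(\rho(t))\sim4\pi t,\qquad \log\rho(t)\sim\int_0^t\GK_{g(s)}(0)\,\df s .
\end{equation}
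\end{thm}

Condition (i) does not depend on the choice of origin, and it always holds if the area is finite. This lets us describe every finite-time singularity on a noncompact surface.

\begin{thm}
\label{thm:extinction}
Suppose that $\Mf$ is noncompact and $T<\infty$ in Theorem \ref{thm:existence}. Then for every $x\in\Mf$, the pointed surfaces $\bigl(\Mf,\GK_{g(t)}(x)\,g(t),x\bigr)$ converge smoothly as $t\nearrow T$ to a cigar based at its tip, and
\begin{equation}
\label{eq:rate}
\liminf_{t\nearrow T}\;(T-t)^2\,\GK_{g(t)}(x)\ge T .
\end{equation}
Equality holds if, identifying $\Mf$ with $\C$, we have $u(z,0)=o\bigl(|z|^{-2}(\log|z|)^{-2}\bigr)$ as $z\to\infty$.
\end{thm}

The cigar profile and the rate $(T-t)^{-2}$ were predicted formally by King \cite{Kin93}. For compactly supported initial data, they were established by Daskalopoulos and Hamilton \cite{DH04}, Daskalopoulos and del Pino \cite{DdP07} and Daskalopoulos and \v Se\v sum \cite{DS10}. Hui \cite{Hui12} extended this to a class of data that are radial and decreasing near infinity.

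\begin{rmk}
The constant $4\pi$ in Theorem \ref{thm:distortion} is optimal. In \eqref{eq:cigar}, take $b=\ee^{-4/a}$ and let $a\searrow0$. The initial area of $\Disc_1$ tends to $4\pi$, while $\sup_{\Disc_{1/4}}|\nabla\log u(\cdot,t)|\to\infty$ for each $t<1$.
\end{rmk}

\begin{rmk}
On a hyperbolic surface the curvature at a fixed point tends to zero, even in the examples of \cite{GT13}. Geometrisation of the plane is not due to any such decay. If $A(r)\sim\log\log r$, then \eqref{eq:rho} shows that $\int_0^t\GK_{g(s)}(x)\,\df s$ grows exponentially in $t$ at every point $x$. By slowing down $A$, one can make it grow as fast as one likes.
\end{rmk}

\section{Strategy of the proof}

It helps to see first how Theorem \ref{thm:distortion} might fail. The conformal factor could vary rapidly across a small disc because that disc holds a nearly closed sphere, or because it is wrapped many times around a flat region, as for $\ee^{N\operatorname{Re}z}$. Both scenarios turn out to be incompatible with completeness, noncompactness and Chen's bound $\GK\ge-\frac1{2t}$. A third possibility is that the disc holds the tip of a thin cigar. This really occurs, in the examples of \cite{GT13}, and it cannot be excluded by looking at a single time.

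What distinguishes the cigar is its past. As $t$ decreases, the factor \eqref{eq:cigar} concentrates at the origin and $|\nabla\log u|$ becomes larger and larger. We therefore blow up where $|\nabla\log u|$ is almost maximal over the recent past, paying no attention to the size of the curvature. An upper bound for $u$ ensures that the limit is ancient. In Section \ref{sect:limits} we show that such limits are complete. In Section \ref{sect:liouville} we show that a complete ancient solution on $\C$ with $\nabla\log u$ bounded is constant. This yields Theorem \ref{thm:distortion} in Section \ref{sect:distortion}.

If $T=\infty$, then every disc is eventually flowed for long enough, and geometrisation follows by letting $R\to\infty$. If $T<\infty$, then $\delta$ degenerates as $R\to\infty$, and we argue differently. In Section \ref{sect:cigar} we apply Theorem \ref{thm:distortion} to discs that avoid the origin, which gives $|\nabla\log u|\le C/|z|$. This forces a cigar to form with its tip at the origin. The tip of a cigar expands conformally, so it eventually covers any given compact set, and we again obtain a flat limit.

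The remaining results that we quote are stated in Appendix \ref{app}. Geodesic balls are denoted by $\gBall$.

\section{Limits of conformal factors}
\label{sect:limits}

First we check that a gradient bound gives compactness.

\begin{lemma}[\textsf{Regularity}]
\label{lemma:regularity}
Let $u$ be a smooth positive solution of \eqref{eq:flow} on $\Disc_r\times[-\tau,0]$ with
\[
|\log u(0,0)|\le L,\qquad|\nabla\log u|\le L,\qquad\GK\ge-1 .
\]
Then $\log u$ and each of its derivatives are bounded on $\Disc_{r/2}\times[-\tau/2,0]$ in terms of $r$, $\tau$, $L$ and the order of the derivative.
\end{lemma}

\begin{proof}
Since $\partial_t\log u=-2\GK\le2$, we have $\log u\ge-L-Lr-2\tau$. Fix a nonnegative $\varphi\in C_c^\infty(\Disc_r)$ with integral one. Then
\[
\Bigl|\frac{\df}{\df t}\int\varphi u\Bigr|=\Bigl|\int\nabla\varphi\cdot\nabla\log u\Bigr|\le C ,
\]
so $\int\varphi u\le C$ on $[-\tau,0]$. The gradient bound turns this into a pointwise upper bound for $u$. Hence $\partial_tu=\operatorname{div}(u^{-1}\nabla u)$ is uniformly parabolic, and the interior estimates of De Giorgi--Nash and Schauder apply.
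\end{proof}

The next lemma does not involve the flow. It combines the classical length-area method with volume comparison.

\begin{lemma}[\textsf{Completeness of limits}]
\label{lemma:complete}
Let $(\Mf_i,g_i)$ be complete noncompact surfaces with $\GK_{g_i}\ge-1$. Suppose that they contain conformal discs $\Disc_{R_i}$, with $R_i\to\infty$, on which $g_i=u_i|\dz|^2$. If $u_i\to u>0$ smoothly locally on $\C$, then $u|\dz|^2$ is complete.
\end{lemma}

\begin{proof}
Suppose not. Then the limit contains a path from $0$ of length less than some $L$ that leaves every compact set. After increasing $L$, we may assume that $\overline{\Disc}_1\subset\gBall_{g_i}(0;L)$ for large $i$. Below, $C$ depends only on $L$.

Fix $\eta\in(0,\frac12)$ and a large number $S$. For large $i$, each circle $\Gamma_r=\partial\Disc_r$ with $r\le S$ meets $\gBall_{g_i}(0;L)$. Let $\ell(r)$ be the $g_i$-length of $\Gamma_r\cap\gBall_{g_i}(0;L+1)$. By Cauchy--Schwarz and volume comparison,
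\[
\int_1^S\ell(r)^2\,\frac{\df r}r\le2\pi\Vol_{g_i}\gBall_{g_i}(0;L+1)\le C .
\]
If $S$ was chosen large enough in terms of $\eta$ and $L$, then $\ell(r)\le\eta$ for some $r\in(1,S)$. This circle cannot leave $\gBall_{g_i}(0;L+1)$, since that would force $\ell(r)\ge1$. Its total length is therefore at most $\eta$.

Because $\Mf_i$ is complete and noncompact, there is a point $q$ at distance exactly one from $\overline{\Disc}_r$. Let $\Theta$ be the set of initial directions of minimising geodesics from $q$ to points of $\overline{\Disc}_1$. Each of these geodesics has length at most $2L+2$, and crosses $\Gamma_r$ at a distance between $1$ and $1+\eta$ from $q$. Write the area element in polar coordinates about $q$ as $J(\theta,s)\,\df s\,\df\theta$. Up to the cut locus, $J(\theta,s)/\sinh s$ is nonincreasing in $s$, so
\[
\Vol_{g_i}\Disc_1\le C\int_\Theta J(\theta,s)\,\df\theta\qquad\text{for every }s\in[1-\eta,1].
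\]
We integrate over these $s$. All the points $\exp_q(s\theta)$ involved lie within $2\eta$ of $\Gamma_r$, and hence in one ball of radius $3\eta$. Thus $\eta\Vol_{g_i}\Disc_1\le C\eta^2$. Letting $i\to\infty$ and then $\eta\to0$, we find that $\int_{\Disc_1}u=0$, a contradiction.
\end{proof}

\section{Liouville theorem using reflection in circles}
\label{sect:liouville}

Given a conformal metric $g=u|\dz|^2$ on $\C$, we define
\begin{equation}
\label{eq:m}
m(r)=r^2\exp\Bigl(\frac1{2\pi}\int_0^{2\pi}\log u(r\ee^{\mathrm i\theta})\,\df\theta\Bigr),
\qquad
\sigma(r)=\frac{\df\log m}{\df\log r}.
\end{equation}
The divergence theorem and Jensen's inequality give
\begin{equation}
\label{eq:sigma}
\sigma(r)=2-\frac1\pi\int_{\Disc_r}\GK\,\df\mu_g,
\qquad
\Vol_g\Disc_r\ge2\pi\int_0^rm(s)\,\frac{\df s}s .
\end{equation}
If $g$ is complete and $\GK\ge0$, then its total curvature is at most $2\pi$ by the Cohn-Vossen inequality. In that case $\sigma\ge0$, so $m$ is nondecreasing.

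\begin{lemma}[\textsf{Lower bounds}]
\label{lemma:lower}
Suppose that $g=u|\dz|^2$ is complete on $\C$, with $\GK\ge0$ and $|\nabla\log u|\le L$. Then
\begin{equation}
\label{eq:logarea}
\Vol_g\Disc_r\ge2\pi\ee^{-L}u(0)\log r\qquad\text{for all }r>1,
\end{equation}
and $u(z)\ge c(1+|z|)^{-2}$ for some $c>0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:sigma}, since $m(s)\ge m(1)\ge\ee^{-L}u(0)$ for $s\ge1$. For the second, set
\[
P(z)=\frac1\pi\int_\C\log\frac{|z-\zeta|}{1+|\zeta|}\;\GK(\zeta)\,\df\mu_g(\zeta).
\]
Then $P(z)\le2\log(1+|z|)$. The function $h=\log u+P$ is harmonic and bounded above by $C(1+|z|)$, so it is affine. In particular $P$ is Lipschitz.

As $P$ is subharmonic, its mean over $\partial\Disc_r$ is at least $P(0)$. The mean of $|P|$ over $\partial\Disc_r$ is therefore $O(\log r)$. If $|P|\ge\eps r$ at some point of this circle, then the Lipschitz bound gives $|P|\ge\eps r/2$ on a fixed proportion of it, which is impossible for large $r$. Hence $P=o(|z|)$. If $h$ were not constant, then $u=\ee^{h-P}$ would decay exponentially along a ray, contradicting completeness. So $h$ is constant, and $u\ge\ee^h(1+|z|)^{-2}$.
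\end{proof}

We now compare a solution with its reflections in circles, as in the method of moving spheres \cite{LZ95}. Reflection in lines was applied to \eqref{eq:flow} in \cite{DS10}, where compact support orders the two solutions at the initial time. Here there is no initial time. Instead we show that any failure of the ordering would have to grow too fast in the past.

\begin{prop}
\label{prop:liouville}
Let $u$ be a smooth positive solution of \eqref{eq:flow} on $\C\times(-\infty,0]$. Suppose that each metric $g(t)=u(\cdot,t)|\dz|^2$ is complete with $\GK\ge0$, and that $|\nabla\log u|\le L$ everywhere. Then $u$ is constant.
\end{prop}

\begin{proof}
We have $\frac{\df}{\df t}\Vol_{g(t)}\Disc_r=-2\int_{\Disc_r}\GK\,\df\mu_{g(t)}\ge-4\pi$. With \eqref{eq:logarea} this gives
\[
2\pi\ee^{-L}u(0,t)\log r\le\Vol_{g(0)}\Disc_r+4\pi|t| .
\]
Since $r$ is arbitrary, $u(0,t)=o(|t|)$ as $t\to-\infty$. Fix a disc $B=\Disc_r(a)$. By the gradient bound,
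\begin{equation}
\label{eq:sublinear}
U(t):=\sup_Bu(\cdot,t)=o(|t|)\qquad\text{as }t\to-\infty .
\end{equation}
The pull-back of the flow under inversion in $\partial B$ has conformal factor
\[
u^*(z,t)=\frac{r^4}{|z-a|^4}\;u\Bigl(a+\frac{r^2}{\bar z-\bar a},\,t\Bigr).
\]
This solves \eqref{eq:flow} away from $a$, and equals $u$ on $\partial B$. Because $\GK\ge0$, Lemma \ref{lemma:lower} gives $u(z,t)\ge u(z,0)\ge c(1+|z|)^{-2}$. Hence $u^*\to\infty$ as $z\to a$, uniformly in $t$. The function $\psi=\log u-\log u^*$ thus vanishes on $\partial B$, and is negative near $a$, locally uniformly in $t$.

Set $\varphi=r^2-|z-a|^2$ and
\[
E(t)=\int_B\varphi\,(u-u^*)_+ .
\]
Then $E$ is locally Lipschitz, and $E'=\int_{B\cap\{\psi>0\}}\varphi\,\Delta\psi$ for almost every $t$. Let $f$ be a smooth convex function that vanishes on $(-\infty,0]$. Both $\varphi$ and $f(\psi)$ vanish on $\partial B$, so
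\[
\int_B\varphi f'(\psi)\Delta\psi\le\int_B\varphi\,\Delta\bigl(f(\psi)\bigr)=\int_Bf(\psi)\Delta\varphi=-4\int_Bf(\psi).
\]
Let $f'$ increase to the indicator function of $(0,\infty)$. Using $(u-u^*)_+=u(1-\ee^{-\psi})_+\le U\psi_+$, we obtain
\[
E'\le-4\int_B\psi_+\le-\frac{4}{r^2U(t)}\,E .
\]
By \eqref{eq:sublinear} there is a $t_0<0$ such that $E'\le-2E/|t|$ for almost every $t\le t_0$. So $E/t^2$ is nonincreasing on $(-\infty,t_0]$. It tends to zero as $t\to-\infty$, because $E\le\pi r^4U$. Therefore $E=0$ for $t\le t_0$, and since $E'\le0$, for all $t$.

We have shown that $\psi\le0$ in $B$. If $\nu$ is the outward unit normal of $B$, it follows that
\[
0\le\partial_\nu\psi=2\,\partial_\nu\log u+\frac4r\qquad\text{on }\partial B .
\]
Given any point and any unit vector $\nu$, there are arbitrarily large discs with that boundary point and that normal. Hence $\nabla\log u=0$, and then $\partial_tu=0$ by \eqref{eq:flow}.
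\end{proof}

\section{Distortion estimate}
\label{sect:distortion}

For a complete flow, an upper bound for $u$ alone now controls all the derivatives of $\log u$.

\begin{prop}
\label{prop:distortion}
Let $U,r>0$, and let $g(t)$, $t\in[t_0-Ur^2,t_0]$, be a complete Ricci flow on a noncompact surface. Suppose that $u\le U$ on a conformal disc $\Disc_r$ at all these times. Then
\[
\bigl|\nabla^k\log u(0,t_0)\bigr|\le C_k\,r^{-k}\qquad\text{for all }k\ge1,
\]
where $C_k$ depends only on $k$.
\end{prop}

\begin{proof}
Replacing $u$ by $U^{-1}u\bigl(rz,t_0+Ur^2(t-1)\bigr)$, we may assume that $U=r=t_0=1$. By Theorem \ref{thm:chen}, $\GK\ge-1$ for $t\in[\frac12,1]$. On $\overline{\Disc}_{1/2}\times[\frac12,1]$ define
\[
d(z,t)=\min\Bigl\{\tfrac12-|z|,\ \sqrt{t-\tfrac12}\Bigr\}.
\]

\begin{description}
\item[Claim.] The function $d\,|\nabla\log u|$ is bounded by a universal constant.

\item[\textit{\mdseries Proof of Claim.}]
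Otherwise there are flows $g_i$ as above, with conformal factors $u_i$, for which its maximum tends to infinity. Let the maximum be attained at $(z_i,t_i)$, and denote the values of $d$, $|\nabla\log u_i|$ and $u_i$ at that point by $d_i$, $q_i$ and $a_i$. Then $d_iq_i\to\infty$, $q_i\to\infty$ and $a_i\le1$. On $\Disc_{d_i/2}(z_i)\times[t_i-d_i^2/2,t_i]$ we have $d\ge d_i/2$, and so $|\nabla\log u_i|\le2q_i$. Consider
\[
\tilde u_i(z,s)=\frac1{a_i}\,u_i\Bigl(z_i+\frac z{q_i},\,t_i+\frac{a_is}{q_i^2}\Bigr).
\]
This is the conformal factor of the complete Ricci flow $a_i^{-1}q_i^2\,g_i(t_i+a_iq_i^{-2}s)$. Because $a_i\le1$, for all $s\in[-d_i^2q_i^2/2,0]$ the curvature of this flow is at least $-q_i^{-2}$, and
\[
|\nabla\log\tilde u_i|\le2\qquad\text{on }\Disc_{d_iq_i/2}.
\]
Moreover $\tilde u_i(0,0)=1$ and $|\nabla\log\tilde u_i(0,0)|=1$.

By Lemma \ref{lemma:regularity}, a subsequence converges smoothly locally to a nonconstant positive solution on $\C\times(-\infty,0]$ with $\GK\ge0$ and $|\nabla\log u|\le2$. By Lemma \ref{lemma:complete}, the limit is complete at each time. This contradicts Proposition \ref{prop:liouville}.\hfill//
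\end{description}

The claim bounds $|\nabla\log u|$ on $\Disc_{1/4}\times[\frac34,1]$. Set $a=u(0,1)\le1$. Applying Lemma \ref{lemma:regularity} to $a^{-1}u(z,1+as)$ on $\Disc_{1/4}\times[-\frac14,0]$ bounds the higher derivatives.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:distortion}}]
Let $t_1=t/\sqrt{1+\delta}$. By Theorem \ref{thm:TY}, we have $u\le U:=C(\delta)\,t/R^2$ on $\Disc_{R/2}\times[t_1,t]$. Choose $c=c(\delta)\in(0,\frac14)$ so small that $r=cR$ satisfies $Ur^2\le t-t_1$. Then Proposition \ref{prop:distortion} applies to $\Disc_r(z)$ for each $z\in\Disc_{R/4}$.
\end{proof}

\section{Formation of a cigar}
\label{sect:cigar}

In this section $g(t)=u(\cdot,t)|\dz|^2$ is a flow on $\C$ from Theorem \ref{thm:existence}, and $A(r)=\Vol_{g(0)}\Disc_r$. Thus $A(r)\to4\pi T$ as $r\to\infty$. We write $m(r,t)$ and $\sigma(r,t)$ for the quantities \eqref{eq:m} of $g(t)$, and
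\[
h_r(z)=\frac1{|z|^2\log^2(|z|/r)}
\]
for the conformal factor of the complete hyperbolic metric on $\{|z|>r\}$. For $\eps>0$ the flow $(2t+\eps)h_r|\dz|^2$ is maximally stretched. It gives $\{|z|>Lr\}$ the area $2\pi(2t+\eps)/\log L$.

\begin{lemma}[\textsf{Loss of area}]
\label{lemma:area}
For all $r>0$, $L>1$ and $t\in[0,T)$,
\[
\Vol_{g(t)}\Disc_{Lr}\ge A(r)-4\pi t\Bigl(1+\frac1{\log L}\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $A(r)>4\pi t$. For small $\eps>0$, choose a smooth conformal metric $\tilde g_0\le g(0)$ on $\C$, of finite area at least $A(r)-\eps$, with $\tilde g_0\le\eps h_r|\dz|^2$ on $\{|z|>r\}$. Its flow $\tilde g$ from Theorem \ref{thm:existence} still exists at time $t$, when it has area at least $A(r)-\eps-4\pi t$. By maximal stretchedness, $\tilde g(t)\le g(t)$ on $\C$ and $\tilde g(t)\le(2t+\eps)h_r|\dz|^2$ on $\{|z|>r\}$. Subtract the area outside $\Disc_{Lr}$ and let $\eps\to0$.
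\end{proof}

\subsection{Slowly varying area}

Suppose that a metric $g=u|\dz|^2$ satisfies $|\nabla\log u|\le C_1/|z|$ on $\Disc_r\setminus\{0\}$. Then $|z|^2u$ changes by at most a bounded factor on each dyadic annulus, and is comparable there to $m$. Hence, with $C$ depending only on $C_1$,
\begin{equation}
\label{eq:comparable}
m(r)\le C\Vol_g\Disc_r,\qquad\text{and}\qquad
\Vol_g\Disc_r\le\frac C\beta\,m(r)\quad\text{if $\sigma\ge\beta>0$ on $(0,r)$.}
\end{equation}
For the cigar $(1+|z|^2)^{-1}$ we have $\sigma(r)=2/(1+r^2)$. This suggests how to find $\rho(t)$.

\begin{lemma}[\textsf{Choice of scale}]
\label{lemma:scale}
Suppose that $A(2r)/A(r)\to1$. For $t$ close to $T$ there is a smallest radius $\rho(t)$ with $\sigma(\rho(t),t)=1$, and $m(\rho(t),t)/t\to0$ as $t\nearrow T$. Moreover, there are constants $C_k$ such that for each $L\ge1$, once $t$ is close enough to $T$,
\begin{equation}
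\label{eq:annular}
\bigl|\nabla^k\log u(z,t')\bigr|\le C_k|z|^{-k}\qquad\text{for }0<|z|\le L\rho(t),\quad t'\in[t/2,t],\quad k\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Note that $\sigma(r,t)\to2$ as $r\to0$.

Suppose first that $T<\infty$. As the initial area is finite, there is a $\theta\in(0,\frac12)$ such that every disc $\Disc_{\theta|z|}(z)$ has initial area at most $T$. For $t\ge T/2$, Theorem \ref{thm:distortion} with $\delta=1$ then gives the bounds in \eqref{eq:annular} for all $z\ne0$. If $\sigma(\cdot,t)>1$ everywhere, then $g(t)$ would have infinite area by \eqref{eq:sigma}. So $\rho(t)$ exists, and $m(\rho(t),t)\le C(T-t)$ by \eqref{eq:comparable}.

Now suppose that $T=\infty$, and define $R(t)$ by $A(R(t))=16\pi t$. The hypothesis implies that $A(Lr)/A(r)\to1$ for every $L>0$. Consequently, for each fixed $L\ge1$,
\begin{equation}
\label{eq:thin}
\sup_{0<r\le LR(t)}\bigl(A(Lr)-A(r/L)\bigr)=o(t)\qquad\text{as }t\to\infty .
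\end{equation}
Theorem \ref{thm:distortion}, applied to the discs $\Disc_{|z|/2}(z)$, therefore gives the bounds in \eqref{eq:annular} for $0<|z|\le LR(t)$.

Next fix $N\ge1$, and let $0<|z_0|\le R(t)$. Pull the flow back to $\Disc_N$ by the map $\zeta\mapsto z_0\ee^\zeta$. This map is at most $(N+1)$-to-one, so by \eqref{eq:thin} the pull-back has initial area $o(t)$, uniformly in $z_0$. Theorem \ref{thm:TY} gives $|z_0|^2u(z_0,t)\le Ct/N^2$ for large $t$. Since $N$ is arbitrary,
\[
\sup_{0<r\le R(t)}m(r,t)=o(t).
\]
If $\sigma(\cdot,t)>1$ on $(0,R(t))$ for arbitrarily large $t$, then \eqref{eq:comparable} would give $\Vol_{g(t)}\Disc_{R(t)}=o(t)$ at these times. But by Lemma \ref{lemma:area},
\[
\Vol_{g(t)}\Disc_{R(t)}\ge A(R(t)/\ee)-8\pi t=(8\pi-o(1))\,t .
\]
So for large $t$ the radius $\rho(t)$ exists and is less than $R(t)$, and the lemma follows.
\end{proof}

\begin{prop}
\label{prop:cigar}
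If $A(2r)/A(r)\to1$, then (ii) of Theorem \ref{thm:cigar} holds with the radii from Lemma \ref{lemma:scale}.
\end{prop}

\begin{proof}
Take any sequence $t_i\nearrow T$. It suffices to prove the convergence along a subsequence. Set $\rho_i=\rho(t_i)$ and $\lambda_i=m(\rho_i,t_i)$, so that $\eps_i:=\lambda_i/t_i\to0$. Let $g_i(s)$ be the complete Ricci flow with conformal factor
\[
u_i(z,s)=\frac{\rho_i^2}{\lambda_i}\,u(\rho_iz,\,t_i+\lambda_is),\qquad-\frac1{2\eps_i}\le s\le0,
\]
and let $m_i$, $\sigma_i$ be its quantities \eqref{eq:m}. Its curvature is at least $-\eps_i$ by Theorem \ref{thm:chen}. On any given disc we have $|\nabla^k\log u_i|\le C_k|z|^{-k}$ for large $i$. We must show that nothing concentrates at the origin.

\begin{description}
\item[Claim.] For each $s<0$ there is an $r>0$ such that $\Vol_{g_i(s)}\Disc_r\le1$ for all large $i$.

\item[\textit{\mdseries Proof of Claim.}]
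We have $m_i(1,0)=1$, and $\sigma_i(\cdot,0)\ge1$ on $(0,1)$. So $\Vol_{g_i(0)}\Disc_1\le C$ by \eqref{eq:comparable}. The time derivative of this area is the flux of $\nabla\log u_i$ through $\partial\Disc_1$, which is bounded. Hence
\begin{equation}
\label{eq:backarea}
\Vol_{g_i(s)}\Disc_1\le C(1+|s|).
\end{equation}
Also $m_i(1,s)\ge\ee^{-2\eps_i|s|}\ge\frac12$ for large $i$. By \eqref{eq:sigma} and \eqref{eq:backarea}, there is an $N=N(s)$ such that $m_i(\cdot,s)\le\frac14$ somewhere in $[\ee^{-N},1]$. The mean value theorem gives $r_i\in[\ee^{-N},1]$ with
\[
\sigma_i(r_i,s)\ge\frac{\log2}N=:2\beta .
\]
For $r\le r_i$ and large $i$, \eqref{eq:sigma} and the lower curvature bound give
\[
\sigma_i(r,s)\ge\sigma_i(r_i,s)-\frac{\eps_i}\pi\Vol_{g_i(s)}\Disc_1\ge\beta .
\]
Using both parts of \eqref{eq:comparable}, and \eqref{eq:backarea}, we conclude that for $r\le\ee^{-N}$
\[
\Vol_{g_i(s)}\Disc_r\le\frac C\beta\Bigl(\frac r{r_i}\Bigr)^\beta m_i(r_i,s)\le\frac C\beta\,(\ee^Nr)^\beta(1+|s|).
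\]
This is at most one if $r$ is small.\hfill//
\end{description}

Fix $s<-1$, and apply Theorem \ref{thm:distortion} to $g_i$ with $s$ as the initial time. By the claim, $|\nabla\log u_i|$ is bounded on $\Disc_{r/4}\times[s+1,0]$ independently of $i$. It is thus uniformly bounded on each compact subset of $\C\times(-\infty,0]$. Since $m_i(1,0)=1$, Lemma \ref{lemma:regularity} yields a subsequence converging smoothly locally to a positive solution $u_\infty$ on $\C\times(-\infty,0]$. The limit has $\GK\ge0$, it is complete at each time by Lemma \ref{lemma:complete}, and
\begin{equation}
\label{eq:limit}
|\nabla^k\log u_\infty|\le C_k|z|^{-k},\qquad m_\infty(1,0)=1,\qquad\sigma_\infty(1,0)=1 .
\end{equation}
In particular it is not flat.

The function $m_\infty$ is nondecreasing in $r$ and nonincreasing in $s$. So $|z|^2u_\infty\ge c>0$ for $|z|\ge1$, and then \eqref{eq:limit} with $k=2$ bounds the curvature there. The curvature is therefore bounded on compact time intervals, and Theorem \ref{thm:ancient} shows that the limit is a cigar. Conformal diffeomorphisms of $\C$ are similarities, so
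\[
u_\infty(z,s)=\frac a{b\,\ee^{4s/a}+|z-z_0|^2}
\]
for some $a,b>0$ and $z_0\in\C$. As $s\to-\infty$, the gradient of $\log u_\infty$ becomes unbounded near $z_0$, and \eqref{eq:limit} forces $z_0=0$. Finally $\sigma_\infty(1,0)=2b/(1+b)$, so $b=1$. Thus $u_i(z,0)/u_i(0,0)\to(1+|z|^2)^{-1}$.
\end{proof}

\subsection{Speed of the cigar}

\begin{lemma}[\textsf{Expansion of the tip}]
\label{lemma:speed}
Assume (ii) of Theorem \ref{thm:cigar}, and set $\kappa(t)=\GK_{g(t)}(0)$. Then $\rho(t)^2u(0,t)\,\kappa(t)\to2$ and $\rho(t)\to\infty$. After multiplying $\rho$ by a factor that tends to one, it is smooth near $T$ and
\begin{equation}
\label{eq:speed}
(\log\rho)'=(1+o(1))\,\kappa .
\end{equation}
If $T=\infty$, then $t\kappa(t)\to\infty$.
\end{lemma}

\begin{proof}
The metric $(1+|z|^2)^{-1}|\dz|^2$ has curvature $2/(1+|z|^2)$. This gives the first assertion, and allows us to assume that $\rho^2=2/(\kappa\,u(0,t))$ near $T$. Under Ricci flow $\partial_t\GK=\Delta_g\GK+2\GK^2$, and the right-hand side vanishes at the tip of the cigar. By smooth convergence and scaling, $\kappa'/\kappa^2\to0$. As $\partial_t\log u(0,t)=-2\kappa$, we have $(\log\rho)'=\kappa-\kappa'/2\kappa$, which is \eqref{eq:speed}.

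If $T=\infty$, then $(1/\kappa)'\to0$ gives $t\kappa\to\infty$. If $T<\infty$, then $1/\kappa\le C\Vol_{g(t)}\Disc_{\rho(t)}\le C(T-t)$. In both cases $\int^T\kappa=\infty$, so $\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:cigar}}]
Proposition \ref{prop:cigar} shows that (i) implies (ii). Now assume (ii), and adjust $\rho$ as in Lemma \ref{lemma:speed}. It remains to prove (i) and that $A(\rho(t))\sim4\pi t$; once (i) is known, the adjustment has no effect on \eqref{eq:rho}. Both statements are clear if $T<\infty$, so let $T=\infty$.

For fixed $L>1$, (ii) gives $\Vol_{g(t)}\Disc_{2L\rho(t)}\le C(L)/\kappa(t)=o(t)$. Applying Lemma \ref{lemma:area} and then letting $L\to\infty$, we find that
\[
A(2\rho(t))\le(4\pi+o(1))\,t .
\]
For the opposite bound, suppose that $A(\rho(t))\le4\pi t/(1+\delta)^2$ for some $\delta>0$ and arbitrarily large $t$. Set $t'=t/(1+\delta)$. Lemma \ref{lemma:speed} shows that $\rho(t)/\rho(t')\to\infty$. By Theorem \ref{thm:distortion},
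\[
|\nabla\log u(\cdot,t')|\le\frac{C(\delta)}{\rho(t)}\qquad\text{on }\Disc_{\rho(t)/4}.
\]
But by (ii), the left-hand side equals $(1+o(1))/\rho(t')$ on $\partial\Disc_{\rho(t')}$, which is a contradiction.

Hence $A(\rho(t))\sim A(2\rho(t))\sim4\pi t$. Since $\rho$ is continuous and tends to infinity, (i) follows.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:extinction}}]
By Theorem \ref{thm:existence} we may take $\Mf=\C$, with finite area, and $x=0$. Theorem \ref{thm:cigar} and Lemma \ref{lemma:speed} show that $\kappa(t)g(t)$, pulled back by $z\mapsto\rho(t)z$, converges smoothly locally to the complete metric $2(1+|z|^2)^{-1}|\dz|^2$. This is the first assertion.

For \eqref{eq:rate}, recall that $\GK_{g(t)}\ge-\omega^2$ with $\omega=(2t)^{-1/2}$. Let $E$ be a compact set of $g(t)$-diameter at most $D$, and let $q$ be a point at distance $d$ from $E$. Then $E$ lies in the annulus about $q$ with radii $d$ and $d+D$. The Bishop--Gromov inequality gives
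\[
\Vol_{g(t)}E\le\Bigl(\frac{\cosh\omega(d+D)-1}{\cosh\omega d-1}-1\Bigr)\Vol_{g(t)}\gBall_{g(t)}(q;d).
\]
Letting $d\to\infty$, we obtain
\begin{equation}
\label{eq:BG}
\Vol_{g(t)}E\le(\ee^{\omega D}-1)\,4\pi(T-t).
\end{equation}
Take $E=\overline{\Disc}_{L\rho(t)}$ and write $a(t)=2/\kappa(t)$, which tends to zero. By (ii), the area of $E$ is $\bigl(\pi\log(1+L^2)+o(1)\bigr)a$, and we may take $D=\bigl(\arsinh L+\pi+o(1)\bigr)\sqrt a$. So \eqref{eq:BG} gives
\[
\limsup_{t\nearrow T}\frac{\sqrt{a(t)}}{T-t}\le\frac4{\sqrt{2T}}\cdot\frac{\arsinh L+\pi}{\log(1+L^2)} .
\]
The right-hand side tends to $\sqrt{2/T}$ as $L\to\infty$, which proves \eqref{eq:rate}.

Finally, assume the stated decay. Given $\eps>0$, there is an $r\ge1$ with $u(\cdot,0)\le\eps h_r$ on $\{|z|>r\}$. Then $u\le(2t+\eps)h_r$ there. By \eqref{eq:rate}, $\Vol_{g(t)}\Disc_{\rho(t)}=O\bigl((T-t)^2\bigr)$, so
\[
(4\pi-o(1))(T-t)=\Vol_{g(t)}\{|z|>\rho(t)\}\le\frac{2\pi(2T+\eps)}{\log(\rho(t)/r)} .
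\]
Thus $\limsup\,(T-t)\log\rho(t)\le T$. In view of \eqref{eq:speed}, the inequality \eqref{eq:rate} cannot be strict.
\end{proof}

\section{Geometrisation}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:main}}]
If the universal cover of $(\Mf,g_0)$ is conformal to the sphere or the disc, then by Theorem \ref{thm:known} some rescaling of $g(t)$ converges to a complete metric of constant curvature. Evaluating at $x$, we see that this rescaling agrees asymptotically with ours, up to a constant factor.

Otherwise the universal cover is $\C$, and we may assume that $0$ lies over $x$. The flow lifts to a Ricci flow $u|\dz|^2$ on $\C$ that is complete for $t>0$. We claim that for each $k\ge1$,
\begin{equation}
\label{eq:final}
\nabla^k\log u(\cdot,t)\longrightarrow0\qquad\text{locally uniformly as }t\nearrow T .
\end{equation}
Suppose that $T=\infty$. For each $R>0$, Theorem \ref{thm:distortion} with $\delta=1$ gives $|\nabla^k\log u|\le C(k,1)R^{-k}$ on $\Disc_{R/4}$ at all sufficiently large times. As $R$ is arbitrary, \eqref{eq:final} follows. Suppose instead that $T<\infty$. Then $\Mf=\C$ and the area is finite. Theorem \ref{thm:cigar} gives $|\nabla^k\log u|\le C_k\rho(t)^{-k}$ on $\Disc_{\rho(t)}$ for $t$ near $T$, with $\rho(t)\to\infty$. So \eqref{eq:final} holds again.

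Hence $u(\cdot,t)/u(0,t)\to1$ smoothly locally. In other words, the lift of $g(t)/\lambda(t)$ converges to the complete flat metric $u(0,0)|\dz|^2$. Each of the lifted metrics is invariant under deck transformations, and therefore so is the limit. It descends to the required metric $g_\infty$ on $\Mf$.
\end{proof}

\appendix
\section{\textsl{A priori} estimates and ancient solutions}
\label{app}

\begin{thm}[\textsc{Chen} {\cite[Corollary 2.3]{Che09}}]
\label{thm:chen}
Let $(g(t))_{t\in(0,T]}$ be a smooth complete Ricci flow on a surface. Then $\GK_{g(t)}\ge-\frac1{2t}$.
\end{thm}

The next result is a special case of the main estimate of \cite{TY17}, rescaled from the unit disc. It is purely local, and does not require completeness.

\begin{thm}[\textsc{Topping--Yin} \cite{TY17}]
\label{thm:TY}
Let $u$ be a smooth positive solution of \eqref{eq:flow} on $\Disc_R\times[0,T)$, and let $\delta>0$. If
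\[
\frac{1+\delta}{4\pi}\int_{\Disc_R}u(\cdot,0)\le t<T,
\]
then $u(\cdot,t)\le C(\delta)\,t/R^2$ on $\Disc_{R/2}$.
\end{thm}

The following classification is used only in Proposition \ref{prop:cigar}. It combines work of Hamilton \cite[\S26]{Ham95}, Daskalopoulos and \v Se\v sum \cite{DS06} and Chu \cite{Chu07}; see also the introduction of \cite{DHS12}. By Hamilton's Harnack inequality, the curvature of such a solution is nondecreasing in time, so the hypothesis below is equivalent to a uniform curvature bound.

\begin{thm}
\label{thm:ancient}
Let $(g(t))_{t\in(-\infty,0]}$ be a complete Ricci flow on a noncompact surface, with curvature bounded on compact time intervals. Then it is either flat or a cigar soliton.
\end{thm}

\end{document}
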